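\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
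\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}

\title{On the motivic $t$-structure for commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the motivic $t$-structure on the category generated by commutative algebraic groups of CM type over a global function field. The $\ell$-adic realization of its heart is fully faithful after extension of scalars, and we determine the Galois representations that occur. For rigid analytic motives over $\mathbb{C}_p$ we obtain the $t$-structure for all commutative algebraic groups.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this article we construct, inside Voevodsky's triangulated category, a Tannakian category of mixed motives over a global field which contains abelian varieties of every dimension. We then identify its Tannakian group in terms of Galois representations.

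\medskip

Consider first a split torus over a global field $K$. Its motive is a sum of shifted Tate motives. The rational $K$-theory of $K$ is known by work of Borel and Harder, so Levine's criterion \cite{Lev} gives a $t$-structure on the triangulated category of Tate motives. Its heart is Tannakian of cohomological dimension one, and the points of the torus appear in it as extension classes.

Now let $G$ be any connected commutative algebraic group. Ancona, Enright-Ward and Huber \cite{AEH} proved that
\[ M(G)=\bigoplus_j\Big(\bigwedge\nolimits^j H(G)\Big)[j]\ ,\]
where $H(G)$ is a motive whose realization is the Tate module of $G$. One expects this to be the decomposition of $M(G)$ into its cohomology objects for a motivic $t$-structure. The existence of such a $t$-structure contains the vanishing conjectures of Beauville \cite{Bea} and of Beilinson and Soul\'e for $G$.

Let $K$ be a global field of characteristic $p>0$ and let $\ell\neq p$ be a prime. We say that $G$ is \emph{of CM type} if its abelian part is geometrically isogenous to an abelian variety defined over $\Fb$. There is no condition on the toric part or on the extension class, so $G$ itself need not be isotrivial. Let $\cD(K)$ be the thick subcategory of geometric motives with rational coefficients generated by the Tate twists of the motives of such groups, defined over finite separable extensions of $K$.

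\begin{introtheorem}\label{IntroT}
The category $\cD(K)$ has a bounded $t$-structure for which the tensor product and the $\ell$-adic realizations are exact. Its heart $\cM(K)$ has the following properties.
\begin{enumerate}
\item It is Tannakian over $\Q$. Its objects have weight filtrations, and pure objects are semisimple.
\item It has cohomological dimension one, and $D^b(\cM(K))\simeq\cD(K)$.
\item For all $M,N\in\cM(K)$ one has
\[\Hom(M,N)\otimes\Ql=\Hom_{\Gal(K^s/K)}(M_\ell,N_\ell)\ .\]
\end{enumerate}
\end{introtheorem}

Part (3) is the Tate conjecture for these mixed motives. The next result says which Galois representations they account for.

\begin{introtheorem}\label{IntroGal}
The absolute Galois group of $K$ is Zariski dense in the Tannakian group $\cG_\ell$ of $\cM(K)$. A continuous $\Qlb$-representation $V$, unramified almost everywhere, comes from a representation of $\cG_\ell$ if and only if
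\begin{enumerate}
\item an open subgroup of the geometric Galois group acts unipotently, and
\item almost all Frobenius elements act semisimply, with Weil numbers as eigenvalues.
\end{enumerate}
\end{introtheorem}

See Theorems \ref{Main} and \ref{Galois}. As applications we describe all the rational motivic cohomology of a group of CM type, which gives the two vanishing conjectures for it. We also show that the monodromy group of an object of $\cM(K)$, including its unipotent radical, is independent of $\ell$.

In the analytic setting no hypothesis on $G$ is needed.

\begin{introtheorem}\label{IntroAn}
Let $\mathbf C$ be $\mathbb{C}_p$ or its tilt. The thick subcategory of rigid analytic motives generated by the Tate twists of the motives of all commutative algebraic groups over $\mathbf C$ is the bounded derived category of a Tannakian category over $\Q$ of cohomological dimension one. The objects of the latter are the pairs $(S,N)$, with $S$ a sum of pure motives of abelian type over $\Fb$ and $N:S\to S(-1)$ a morphism.
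\end{introtheorem}

\medskip

The deep input to all three theorems is due to others. It is the Tate conjecture for abelian varieties over finite fields, which Milne \cite{Mi2} reduced to the Hodge conjecture for CM abelian varieties, recently proved in \cite{OAI}. We combine it with the method of Soul\'e, Geisser and Kahn \cite{Kah}, which controls higher Chow groups over a finite field. For the resulting picture over finite fields see Milne \cite{Mi1} and Milne--Ramachandran \cite{MR}.

Over function fields the closest earlier work is that of Jannsen \cite{Ja2} and Broe \cite{Bro}. They deduce the conjectures of Murre and of Beilinson and Bloch for a generic fibre from conjectures for a model over the finite field, and verify these for certain products of elliptic curves. In view of \cite{OAI}, their criteria already give the Chow groups of constant abelian varieties, and we make no claim to that special case. Our contribution is the category of mixed motives and its comparison with Galois representations. Theorem~\ref{IntroAn} relies in addition on the description of analytic motives by Binda, Gallauer and Vezzani \cite{BGV}.

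The argument is short. The motive of a curve over a finite field is built from its Jacobian. Hence morphisms between constant motives over $K$ are computed by motives of abelian type over the finite field, where everything is governed by Frobenius. These morphisms are concentrated in degrees zero and one, and a d\'evissage as in \cite{Lev} gives the $t$-structure. For Theorem \ref{IntroGal} we show that an extension with semisimple Frobenius elements is determined by its restriction to the geometric Galois group.

We fall short of a $t$-structure on the algebraic motives of all commutative groups. For abelian varieties with moduli, or for fields of larger transcendence degree, the same argument would need the motives of arbitrary surfaces over a finite field, about which we prove nothing.

\medskip

Section \ref{secnot} fixes conventions, and Section \ref{secfin} collects what we need over finite fields. Theorems \ref{IntroT}, \ref{IntroGal} and \ref{IntroAn} are proved in Sections \ref{secmain}, \ref{secgal} and \ref{secan}. The applications are in Section \ref{seccons}. Appendix \ref{app} contains the criterion for the existence of a $t$-structure.

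\section{Notations and Generalities}\label{secnot}

We fix distinct primes $p$ and $\ell$. The absolute Galois group of a field $F$ is denoted by $\Gamma_F$. A \emph{Weil $q$-number} of weight $w\in\Z$ is an algebraic number $\alpha$, integral over $\Z[1/q]$, all of whose complex conjugates have absolute value $q^{w/2}$.

\subsection{Motives and realization}\label{formal}
We write $\DM(F)$ for the category of geometric motives over $F$ with rational coefficients, with covariant conventions. It is a rigid, idempotent complete tensor triangulated category. We use the following properties, see \cite{CD1}.
\begin{itemize}
\item Pull-back along a purely inseparable extension is an equivalence.
\item If $\pi:\Spec L\to\Spec F$ is finite and separable, then $M$ is a direct summand of $\pi_*M_L$. If $\pi$ is Galois, then
$\Hom(M,N)=\Hom(M_L,N_L)^{\Gal(L/F)}$.
\item Motives and morphisms over the function field of a smooth variety are obtained as the colimit of those over its dense open subsets.
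\end{itemize}
The $\ell$-adic realization is a covariant tensor triangulated functor which commutes with the six operations \cite{Ay1,CD2}. We denote its cohomology objects by $H^i_\ell(M)$. They are representations of $\Gamma_F$. If they vanish for $i\neq0$, we put $M_\ell=H^0_\ell(M)$.

\subsection{Commutative algebraic groups}
\begin{theorem}[{\cite{AEH}}]\label{AEH}
There is a functor $G\mapsto M_1(G)$ from commutative algebraic groups over $F$ to $\DM(F)$, compatible with base change, with
\[ M(G)\cong\bigoplus_{j}\mathrm{Sym}^jM_1(G)\otimes M(\pi_0(G))\]
naturally in $G$. The sum is finite. The functor $M_1$ is additive, takes exact sequences to triangles, inverts isogenies and kills unipotent groups. One has $M_1(\Gm)=\one(1)[1]$.
\end{theorem}

We put $H(G)=M_1(G)[-1]$. Then $H(G)_\ell$ is the rational Tate module of $G$, and $\mathrm{Sym}^jM_1(G)=(\bigwedge^jH(G))[j]$. For an abelian variety $A$, the motive $M_1(A)$ is the first Chow--K\"unneth component, and a polarization gives
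\begin{equation}\label{dual} H(A)^\vee\cong H(A)(-1)\ .\end{equation}

\subsection{The categories}
\begin{definition}
Let $F$ be a field of characteristic $p$.
\begin{enumerate}
\item A motive $S\in\DM(F)$ belongs to $\cS(F)$ if, over some finite separable extension $L$, it is a direct summand of a finite sum of motives $H(A)_L^{\otimes j}(n)$. Here $A$ is an abelian variety over a finite subfield of $L$, $j\geq0$ and $n\in\Z$.
\item $\cM(F)$ is the closure of $\cS(F)$ under extensions.
\item $\cD(F)$ is the thick triangulated subcategory generated by $\cS(F)$.
\end{enumerate}
\end{definition}

The three categories are stable under tensor products, and under duals by \eqref{dual}. They are stable under pull-back. They are also stable under $\pi_*$ for finite separable $\pi$, as one sees by pulling back to a Galois closure. Artin motives belong to $\cS(F)$. The realization of an object of $\cM(F)$ is concentrated in degree zero.

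\begin{lemma}\label{generators}
The category $\cD(F)$ is generated as a thick subcategory by the motives $\pi_*M(G)(n)$, with $G$ of CM type over a finite separable extension of $F$.
\end{lemma}
\begin{proof}
Let $G$ be of CM type. Over a finite extension its semiabelian part is defined, its torus is split, and its abelian part is isogenous to a constant one. Over this field $H(G)$ lies in $\cM$, so $M(G)$ lies in $\cD$ by Theorem \ref{AEH}. We descend by Section \ref{formal}. Conversely, $H(A)^{\otimes j}[j]$ is a direct summand of $M(A^j)$.
\end{proof}

\section{The case of a finite field}\label{secfin}
Let $k$ be a field with $q$ elements, of characteristic $p$.

\subsection{The Tate conjecture}
\begin{theorem}[Milne, OpenAI, Kahn]\label{Tate}
For every abelian variety $A$ over $k$ and all integers $i$ and $n$, the cycle class map
\[H^i(A,\Q(n))\otimes\Ql\to H^i(A_{\bar k},\Ql(n))^{\Gamma_k}\]
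is bijective.
\end{theorem}
\begin{proof}
By \cite{OAI} and \cite{Mi2}, the full Tate conjecture holds for $A$; see \cite[Theorem 3.1]{Mi3}. Thus the cycles modulo numerical equivalence form a $\Q$-structure on the Tate classes. By \cite{Kah}, a variety of abelian type over $k$ which satisfies the Tate conjecture has rational equivalence equal to numerical equivalence, and has $H^i(A,\Q(n))=0$ for $i\neq2n$. For such $i$ the right hand side vanishes by weights.
\end{proof}

\subsection{The structure of $\cD(k)$}
\begin{proposition}\label{finite}
\begin{enumerate}
\item The category $\cS(k)$ is abelian semisimple, and $\Hom(S,T[i])=0$ for $S,T\in\cS(k)$ and $i\neq0$.
\item One has $\cM(k)=\cS(k)$. Every object of $\cD(k)$ is a finite sum of shifts of objects of $\cS(k)$.
\item For $M\in\cD(k)$, Frobenius acts semisimply on $H^*_\ell(M)$ with Weil $q$-numbers as eigenvalues, and
$\Hom(\one,M)\otimes\Ql=H^0_\ell(M)^{\Gamma_k}$.
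\item Every Weil $q$-number is a Frobenius eigenvalue on some $S_\ell$ with $S\in\cS(k)$.
\item The motive of a smooth curve over $k$ lies in $\cD(k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{dual}, the motive $H(A)^{\otimes j}(n)[i]$ is a direct summand of $M(A^j)^\vee(n+j)[i+j]$. Frobenius is semisimple on the cohomology of an abelian variety. So Theorem \ref{Tate} and Galois descent give (3) for $M=S[i]$ with $S\in\cS(k)$.

Apply this to $S^\vee\otimes T$. We get the vanishing in (1), and we see that $\End(S)\otimes\Ql=\End_{\Gamma_k}(S_\ell)$ is semisimple. A pseudo-abelian $\Q$-linear category with finite-dimensional semisimple endomorphism algebras is abelian semisimple \cite[Lemma 2]{Ja1}. This proves (1). Part (2) follows from Lemma \ref{criterion}, and it gives (3) in general.

Part (4) is as in \cite{Mi1}. After a Tate twist we may suppose that the Weil number $\alpha$ is an algebraic integer of weight $w>0$. A $w$-th root of $\alpha$ is an algebraic integer of weight one. By the Honda--Tate theorem \cite{Tat} it is a Frobenius eigenvalue of an abelian variety $A$. Then $\alpha$ occurs in $H(A)^{\otimes w}$ or in its dual.

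For (5), the Gysin triangle and a finite extension of $k$ reduce us to a projective, geometrically connected curve with a rational point. Its motive is $\one\oplus M_1(J)\oplus\one(1)[2]$, with $J$ the Jacobian.
\end{proof}

\section{Main Theorem}\label{secmain}
From now on $K$ is the function field of a smooth, projective, geometrically connected curve $C$ over $k$. We put $\Gamma=\Gamma_K$ and $\Delta=\ker(\Gamma\to\Gamma_k)$. Representations of $\Gamma$ are finite-dimensional, continuous and unramified almost everywhere.

\subsection{Morphisms between pure objects}
For a representation $V$ of $\Gamma$ put
\[\cH^i(V)=\varinjlim_U H^i(U_{\bar k},V)_{(1)}\ .\]
Here $U$ runs through the dense affine open subsets of $C$ over which $V$ is unramified. The subscript denotes the generalized eigenspace of Frobenius for the eigenvalue $1$. Passing to a generalized eigenspace is exact, so the $\cH^i$ form a $\delta$-functor. They vanish for $i\neq0,1$, because $U$ is an affine curve.

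We have $V^\Gamma\subset\cH^0(V)\subset V^\Delta$. An extension of the trivial representation by $V$ has a class in $\cH^1(V)$, which vanishes exactly when the extension splits over $\Delta$. Thus, for $M\in\cM(K)$, realization defines maps
\[ r^i_M:\Hom(\one,M[i])\otimes\Ql\to\cH^i(M_\ell)\ ,\]
which are compatible with long exact sequences.

\begin{proposition}\label{pure}
For $S\in\cS(K)$ the map $r^i_S$ is bijective for all $i\in\Z$. In particular $\Hom(\one,S[i])=0$ for $i\neq0,1$.
\end{proposition}
\begin{proof}
Suppose first that $S=T_K$ with $T\in\cS(k)$. By continuity and adjunction,
\[\Hom(\one,T_K[i])=\varinjlim_U\Hom_{\DM(k)}(\one,M(U)^\vee\otimes T[i])\ .\]
The motive $M(U)^\vee\otimes T$ lies in $\cD(k)$. Proposition \ref{finite}(3) therefore gives
\begin{equation}\label{key}
\Hom(\one,T_K[i])\otimes\Ql=\varinjlim_U\big(H^i(U_{\bar k},\Ql)\otimes T_\ell\big)^{\Gamma_k}\ .
\end{equation}
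It also shows that Frobenius is semisimple on $H^i(U_{\bar k},\Ql)\otimes T_\ell$. So the right hand side is $\cH^i(S_\ell)$. The identification is $r^i_S$, since realization commutes with the adjunction. Both conclusions pass to direct summands of $T_K$.

In general, choose a finite Galois extension $L/K$ over which $S$ is such a summand. Restriction embeds $H^i(U_{\bar k},S_\ell)$ into the corresponding group for $L$. Hence a power of Frobenius acts semisimply on it, and so does Frobenius. Over both fields $\cH^i(S_\ell)$ is thus the space of Frobenius invariants. As the coefficients have characteristic zero, the space for $K$ is the $\Gal(L/K)$-invariant part of the space for $L$. The same holds for the source of $r^i_S$, and the result follows.
\end{proof}

\begin{corollary}\label{semisimple}
The category $\cS(K)$ is abelian semisimple. Every object of it becomes, over a finite separable extension $L$, the pull-back of an object of $\cS(k_L)$, where $k_L$ is the field of constants of $L$.
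\end{corollary}
\begin{proof}
Proposition \ref{pure} gives $\End(S)\otimes\Ql=\End_\Gamma(S_\ell)$. The representation $S_\ell$ is semisimple, since its restriction to an open subgroup is. We conclude again by \cite[Lemma 2]{Ja1}. By \eqref{key} for $i=0$, the functor $\cS(k_L)\to\cS(L)$ is fully faithful. So idempotents descend to $k_L$.
\end{proof}

The realization of $H(A)^{\otimes j}(n)$ is pure of weight $-j-2n$. There are no non-zero morphisms between generators of different weights. Hence each object of $\cS(k)$ or $\cS(K)$ is canonically a direct sum of pure objects.

\begin{corollary}\label{weights}
Let $S,T\in\cS(K)$ be pure of weights $a$ and $b$. Then $\Hom(S,T[1])$ vanishes unless $a-b\in\{1,2\}$. It is finite-dimensional if $a-b=1$.
\end{corollary}
\begin{proof}
Extend $K$ so that $S^\vee\otimes T$ is constant, and use \eqref{key}. The group $H^1(U_{\bar k},\Ql)$ has weights $1$ and $2$, and its part of weight $1$ is $H^1(C_{\bar k},\Ql)$.
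\end{proof}

\subsection{The $t$-structure}
\begin{theorem}\label{Main}
\begin{enumerate}
\item The category $\cM(K)$ is the heart of a bounded $t$-structure on $\cD(K)$. It has cohomological dimension one, and $D^b(\cM(K))\simeq\cD(K)$.
\item It is Tannakian over $\Q$, with fibre functor $M\mapsto M_\ell$. An object of $\cD(K)$ lies in $\cM(K)$ if and only if its realization is concentrated in degree zero.
\item Every $M\in\cM(K)$ has a unique finite increasing filtration whose $w$-th graded piece lies in $\cS(K)$ and is pure of weight $w$.
\item For $M,N\in\cM(K)$, realization induces isomorphisms
\begin{align*}
\Hom(M,N)\otimes\Ql&\cong\Hom_\Gamma(M_\ell,N_\ell)\ ,\\
\Ext^1(M,N)\otimes\Ql&\cong\cH^1(M_\ell^\vee\otimes N_\ell)\ .
\end{align*}
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The hypotheses of Lemma \ref{criterion} hold by Corollary \ref{semisimple} and by Proposition \ref{pure}, applied to $S^\vee\otimes T$. The cohomological dimension is not zero, since $\Ext^1(\one,\one(1))=K^\times\otimes\Q$.

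(2) We know that $\cM(K)$ is stable under tensor products and duals, and $\End(\one)=\Q$. Short exact sequences in the heart are triangles, so $M\mapsto M_\ell$ is exact. Every non-zero object has a non-zero subobject in $\cS(K)$, on which realization is faithful. So the functor is faithful. It follows that $H^i_\ell(M)$ is the realization of the $i$-th cohomology object of $M\in\cD(K)$, and that it vanishes only if this object does.

(3) The simple objects of $\cM(K)$ lie in $\cS(K)$ and are pure. By Corollary \ref{weights}, an extension of a simple object by one of larger or equal weight splits. So a composition series can be reordered by increasing weight, and the pieces of a fixed weight are semisimple. Uniqueness holds because objects with disjoint sets of weights have no non-zero morphisms.

(4) By duality we may take $M=\one$. The source and the target of $r^*_N$ are $\delta$-functors in $N$, and $r^*_N$ is bijective for $N\in\cS(K)$. By the five lemma and induction on the length, it is bijective for all $N$. Finally $r^0_N$ factors through the subspace $N_\ell^\Gamma$ of $\cH^0(N_\ell)$, so these two spaces are equal.
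\end{proof}

Together with Lemma \ref{generators}, this proves Theorem \ref{IntroT}.

\section{Comparison with Galois representations}\label{secgal}
In this section representations have coefficients in $\Qlb$, and $M_\ell$ stands for $M_\ell\otimes\Qlb$.

\subsection{Admissible representations}
\begin{definition}
A representation of $\Gamma$ is \emph{admissible} if
\begin{enumerate}
\item an open subgroup of $\Delta$ acts unipotently, and
\item for almost all places $v$, the Frobenius element at $v$ acts semisimply and its eigenvalues are Weil $q^{\deg v}$-numbers.
\end{enumerate}
\end{definition}
Admissible representations are stable under sums, subquotients, tensor products and duals, and under restriction to finite extensions of $K$.

\begin{lemma}\label{necessary}
For $M\in\cM(K)$ the representation $M_\ell$ is admissible.
\end{lemma}
\begin{proof}
Both conditions can be checked over a finite separable extension. By Corollary \ref{semisimple} we may suppose that $M$ is an iterated extension of motives $T_K$ with $T\in\cS(k)$. Then $\Delta$ acts unipotently. The iterated extension spreads out over a dense open subset $U\subset C$. Its fibre at a closed point $v$ of $U$ lies in $\cM(k(v))$, and Proposition \ref{finite}(3) gives the second condition.
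\end{proof}

\begin{lemma}\label{split}
Let $0\to W\to E\to\Qlb\to0$ be an exact sequence with $E$ admissible. If its class in $\cH^1(W)$ vanishes, then it splits.
\end{lemma}
\begin{proof}
By hypothesis $E^\Delta\to\Qlb$ is surjective. The group $\Gamma_k$ acts on $E^\Delta$, and the Frobenius element at a place $v$ acts on it as a power of the Frobenius of $k$. Hence the latter is semisimple on $E^\Delta$, and $1$ has an invariant lift.
\end{proof}

\begin{proposition}\label{embed}
Every admissible representation $V$ embeds into $M_\ell$ for some $M\in\cM(K)$.
\end{proposition}
\begin{proof}
For a finite separable extension $L/K$, the representation $V$ embeds into the induction of its restriction to $\Gamma_L$. Induction is the realization of $\pi_*:\cM(L)\to\cM(K)$. So we may extend $K$ and suppose that $\Delta$ acts unipotently. As $\Delta$ is normal, the irreducible subquotients of $V$ are then characters of $\Gamma_k$.

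We argue by induction on the dimension. Write
\[0\to V'\to V\to\chi\to0\ ,\]
with $\chi$ such a character, and choose an embedding $V'\subset N_\ell$ with $N\in\cM(K)$. The push-out
\[0\to N_\ell\to E\to\chi\to0\]
contains $V$. It is admissible, being a quotient of $V\oplus N_\ell$.

By Proposition \ref{finite}(4), the character $\chi$ is a direct summand of $S_\ell$ for some $S\in\cS(K)$. By Theorem \ref{Main}(4), restriction to this summand gives a surjection
\[\Ext^1(S,N)\otimes\Qlb\to\cH^1(\chi^{-1}\otimes N_\ell)\ .\]
Let $\sum_{j=1}^m e_j\otimes c_j$ be a preimage of the class of $E$. We may suppose that $m\geq1$ and that the $c_j$ are non-zero. Let $M$ be the extension of $S^m$ by $N$ with components $e_1,\dots,e_m$. Embed $\chi$ into $S_\ell^m$ by $(c_1,\dots,c_m)$, and let $E'\subset M_\ell$ be its preimage.

The extensions $E$ and $E'$ have the same class in $\cH^1(\chi^{-1}\otimes N_\ell)$. Their Baer difference is a subquotient of $E\oplus E'$, so it is admissible. By Lemma~\ref{split}, applied after twisting by $\chi^{-1}$, it splits. Hence $V\subset E\cong E'\subset M_\ell$.
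\end{proof}

\subsection{The motivic Galois group}
Let $\cG_\ell$ be the group scheme of tensor automorphisms of the fibre functor $M\mapsto M_\ell$. The Galois action defines a homomorphism $\Gamma\to\cG_\ell(\Qlb)$.

\begin{theorem}\label{Galois}
Restriction to $\Gamma$ is an equivalence between the category of representations of $\cG_\ell$ and the category of admissible representations. The image of $\Gamma$ is Zariski dense in $\cG_\ell$.
\end{theorem}
\begin{proof}
Every representation of $\cG_\ell$ is a subquotient of some $M_\ell$. So its restriction is admissible by Lemma \ref{necessary}.

Let $V\subset M_\ell$ be stable under $\Gamma$. By Proposition \ref{embed}, applied to $M_\ell/V$, it is the kernel of a $\Gamma$-equivariant map $M_\ell\to N_\ell$ with $N\in\cM(K)$. By Theorem \ref{Main}(4) this map is a linear combination of realizations of morphisms. Hence it commutes with $\cG_\ell$, and $V$ is stable under $\cG_\ell$.

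It follows that $\Gamma$ and $\cG_\ell$ have the same stable subspaces in every representation of $\cG_\ell$. Applied to graphs of maps, this shows that restriction is fully faithful. Combined with Proposition \ref{embed}, it shows that restriction is essentially surjective. Density follows from \cite[Proposition 2.21]{DM}.
\end{proof}

\section{Rigid analytic motives}\label{secan}
Let $\mathbf C$ be $\mathbb C_p$ or its tilt. Its residue field is $\Fb$.

\subsection{Motives with monodromy}
We use the following result.

\begin{theorem}[{\cite[Theorem 1.3]{BGV}}]\label{BGV}
The tensor category of compact rigid analytic motives over $\mathbf C$ with rational coefficients is equivalent to the category of pairs $(M,N)$, with $M\in\DM(\Fb)$ and $N:M\to M(-1)$.
\end{theorem}

The pairs are formed in the sense of $\infty$-categories. This means that morphisms from $(M,N)$ to $(M',N')$ are computed by the fibre of
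\begin{equation}\label{fibre}
R\Hom(M,M')\to R\Hom(M,M'(-1))\ ,\qquad f\mapsto N'f-fN\ .
\end{equation}
The generic fibre of a smooth formal scheme with special fibre $Y$ has motive $(M(Y),0)$.

Let $\cD_N$ be the subcategory of pairs with $M\in\cD(\Fb)$. It is a thick tensor subcategory. Parts (1) and (2) of Proposition \ref{finite} hold over $\Fb$ by passing to the colimit, since the spaces of morphisms have bounded dimension and therefore stabilize. The decomposition by weights also persists.

\begin{lemma}\label{anlemma}
Each of the following generates $\cD_N$ as a thick subcategory:
\begin{enumerate}
\item the pairs $(S,0)$ with $S\in\cS(\Fb)$;
\item the motives $M(G)^\an(n)$, with $G$ a commutative algebraic group over $\mathbf C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $M=\bigoplus_wM_w$, where $M_w$ is a sum of shifts of objects of $\cS(\Fb)$ of weight $w$. The operator $N$ maps $M_w$ to $M_{w-2}(-1)$. So $(M,N)$ is an iterated extension of the pairs $(M_w,0)$.

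(2) We first show that $M(G)^\an$ lies in $\cD_N$. Every abelian variety is an isogeny factor of a Jacobian. By Theorem \ref{AEH} it therefore suffices to treat the motive of a smooth projective curve $X$. Choose a strictly semistable formal model $\mathfrak X$, with smooth locus $\mathfrak X^\circ$. The motive of the generic fibre $\mathfrak X^\circ_\eta$ lies in $\cD_N$ by Proposition \ref{finite}(5).

Each node has a Zariski neighbourhood which is \'etale over the standard model of a closed annulus, and contains no other point above the node of this model. By Nisnevich excision, the cone of $M(\mathfrak X^\circ_\eta)\to M(X)^\an$ is the sum, over the nodes, of the motives of these annuli relative to their two boundary circles. The inclusion of a circle into a closed annulus induces an isomorphism of motives \cite[Chapter 1]{Ay2}, and a circle has motive $(M(\Gm),0)$. Hence the cone lies in $\cD_N$, and so does $M(X)^\an$.

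Conversely, the thick subcategory generated by the motives in (2) is stable under tensor products. A smooth projective curve over $\Fb$ lifts to the valuation ring of $\mathbf C$, and so does its Jacobian $J$. Thus the subcategory contains $(M(J),0)$, and therefore all the pairs in (1).
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{IntroAn}]
For $S,T\in\cS(\Fb)$, formula \eqref{fibre} gives
\[\Hom\big((S,0),(T,0)[i]\big)=\Hom(S,T[i])\oplus\Hom(S,T(-1)[i-1])\ .\]
This is $\Hom(S,T)$ for $i=0$, it is $\Hom(S,T(-1))$ for $i=1$, and it vanishes otherwise. By Lemmas \ref{anlemma} and \ref{criterion}, the category $\cD_N$ is the bounded derived category of the extension closure of the pairs $(S,0)$, and this heart has cohomological dimension one.

The category $\cS(\Fb)$ is closed under extensions. By the proof of Lemma \ref{anlemma}(1), the heart therefore consists of the pairs $(S,N)$ with $S\in\cS(\Fb)$. By \eqref{fibre}, its morphisms are the morphisms of $\cS(\Fb)$ which commute with $N$. It is stable under tensor products and duals, and $(S,N)\mapsto S_\ell$ is a fibre functor.
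\end{proof}

\section{Consequences}\label{seccons}
We return to the global function field $K$.

\subsection{Motivic cohomology of commutative groups}
\begin{theorem}\label{cohomology}
Let $G$ be a smooth connected commutative algebraic group of CM type over $K$, and put $H=H(G)$. For all $i,n\in\Z$ there is a natural decomposition
\[H^i(G,\Q(n))=\Hom\Big(\bigwedge\nolimits^iH,\one(n)\Big)\oplus\Ext^1\Big(\bigwedge\nolimits^{i-1}H,\one(n)\Big)\ .\]
Moreover:
\begin{enumerate}
\item Multiplication by $m$ on $G$ acts by $m^i$ on the first summand and by $m^{i-1}$ on the second.
\item After tensoring with $\Ql$, the two summands are
\[H^i(G_{\bar K},\Ql(n))^\Gamma\quad\text{and}\quad\cH^1\big(H^{i-1}(G_{\bar K},\Ql(n))\big)\ .\]
\item $H^i(G,\Q(n))=0$ if $i<0$, and also if $i=0$ and $n\neq0$.
\item The rational Suslin homology of $G$ is $\Q\oplus (G(K)\otimes\Q)$ in degree zero. It vanishes in degrees at least two.
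\item If $G$ is an abelian variety, then $\CH^n(G)_\Q$ is finite-dimensional, and $H^i(G,\Q(n))=0$ unless $i\in\{2n-1,2n\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{generators} and Theorem \ref{Main}(2), the motive $H$ lies in $\cM(K)$. Theorem \ref{AEH} gives
\[H^i(G,\Q(n))=\bigoplus_j\Hom\Big(\bigwedge\nolimits^jH,\one(n)[i-j]\Big)\ ,\]
and only $j=i$ and $j=i-1$ contribute. This proves the decomposition, together with (1) and (3). Part (2) is Theorem \ref{Main}(4).

In the same way, the $i$-th Suslin homology group is
\[\Hom(\one[i],M(G))=\Hom\Big(\one,\bigwedge\nolimits^iH\Big)\oplus\Ext^1\Big(\one,\bigwedge\nolimits^{i+1}H\Big)\ .\]
The weights of $\bigwedge^jH$ are at most $-j$. So both terms vanish for $i\geq2$, the second by Corollary \ref{weights}. For $i=0$ the second term is $\Hom(\one,M_1(G))$, which is $G(K)\otimes\Q$ by the construction of $M_1$ in \cite{AEH}. If $G$ is an abelian variety, then $\bigwedge^jH$ is pure of weight $-j$, and (5) follows from Corollary \ref{weights}.
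\end{proof}

\begin{remark}
For abelian varieties and $i=2n$, parts (1) and (2) contain Beauville's conjectures \cite{Bea}: the eigenspaces of negative index vanish, and the eigenspace of index zero injects into cohomology. Compare \cite{Ja2,Bro} for this case. For semiabelian varieties, the eigenspaces in motivic homology were studied by Sugiyama \cite{Sug}.
\end{remark}

\subsection{Independence of $\ell$}
\begin{corollary}
Let $M\in\cM(K)$. There is an algebraic group $\cG_M$ over $\overline\Q$, with a faithful representation $V_M$, which has the following property. For every $\ell\neq p$ and every embedding $\overline\Q\subset\Qlb$, there is an isomorphism $V_M\otimes\Qlb\cong M_\ell\otimes\Qlb$ which identifies $\cG_M\otimes\Qlb$ with the Zariski closure of the image of $\Gamma$.
\end{corollary}
\begin{proof}
The Tannakian subcategory generated by $M$ has a fibre functor $\omega$ over $\overline\Q$, and any two of its fibre functors over an algebraically closed field are isomorphic \cite{Del}. Let $\cG_M$ be the group of tensor automorphisms of $\omega$, and put $V_M=\omega(M)$. Over $\Qlb$ this group becomes the image of $\cG_\ell$ in the linear group of $M_\ell\otimes\Qlb$. We conclude by Theorem \ref{Galois}.
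\end{proof}

\begin{remark}
Chin \cite{Chi} proved independence of $\ell$ for the neutral component of the monodromy group of any semisimple pure compatible system on a curve. The groups considered there are reductive. The corollary concerns a narrower class of pure objects, but it includes the unipotent radical.
\end{remark}

\appendix
\section{Construction of $t$-structures}\label{app}

\subsection{The criterion}
The following is a variant of the argument of \cite{Lev}. For classes of objects $\mathcal A$ and $\mathcal B$ of a triangulated category, $\mathcal A*\mathcal B$ denotes the class of those $X$ which fit into a triangle $A\to X\to B$ with $A\in\mathcal A$ and $B\in\mathcal B$. This operation is associative.

\begin{lemma}\label{criterion}
Let $\cS$ be a full additive subcategory of the homotopy category of a stable $\infty$-category. Suppose that $\cS$ is abelian semisimple, and that $\Hom(S,T[i])=0$ for $S,T\in\cS$ and $i\neq0,1$. Let $\cM$ be the closure of $\cS$ under extensions, and let $\cD$ be the thick subcategory generated by $\cS$.

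Then $\cM$ is the heart of a bounded $t$-structure on $\cD$. It has cohomological dimension at most one, and $D^b(\cM)\simeq\cD$. Every object of $\cD$ is the sum of its shifted cohomology objects.
\end{lemma}
\begin{proof}
By d\'evissage, $\Hom(M,N[i])=0$ for $M,N\in\cM$ and $i\neq0,1$. A morphism $f$ of $\cS$ is the sum of an isomorphism and a zero morphism, so its cone is $\ker(f)[1]\oplus\operatorname{coker}(f)$. Hence $\cS*\cS[1]\subset\cS[1]*\cS$. Exchanging neighbouring factors repeatedly, we get
\[\cM*\cM[1]\subset\cM[1]*\cM\ .\]
A full additive subcategory which has this property, is closed under extensions and has no morphisms of negative degree is the heart of a bounded $t$-structure on the triangulated subcategory that it generates \cite[1.3.13, 1.3.14]{BBD}. A triangulated category with a bounded $t$-structure is idempotent complete \cite{LC}, so this subcategory is $\cD$.

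The natural functor $D^b(\cM)\to\cD$ is bijective on $\Hom$ and $\Ext^1$ between objects of $\cM$, and injective on $\Ext^2$ \cite[3.1.17]{BBD}. So $\Ext^2$ vanishes in $\cM$, and with it all higher Yoneda extension groups. The functor is therefore an equivalence. The last assertion holds in the bounded derived category of any abelian category of cohomological dimension at most one.
\end{proof}

\begin{thebibliography}{AEH}

\bibitem[AEH]{AEH} G.~Ancona, S.~Enright-Ward and A.~Huber. On the motive of a commutative algebraic group. \emph{Doc. Math.}, 20:807--858, 2015.

\bibitem[Ay1]{Ay1} J.~Ayoub. La r\'ealisation \'etale et les op\'erations de Grothendieck. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 47:1--145, 2014.

\bibitem[Ay2]{Ay2} J.~Ayoub. Motifs des vari\'et\'es analytiques rigides. \emph{M\'em. Soc. Math. Fr.}, 140--141, 2015.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

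\bibitem[Bea]{Bea} A.~Beauville. Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne. \emph{Math. Ann.}, 273:647--651, 1986.

\bibitem[BGV]{BGV} F.~Binda, M.~Gallauer and A.~Vezzani. Motivic monodromy and $p$-adic cohomology theories. arXiv:2306.05099.

\bibitem[Bro]{Bro} M.~Broe. On the Beilinson--Bloch conjecture over function fields. arXiv:2505.00696.

\bibitem[CD1]{CD1} D.-C.~Cisinski and F.~D\'eglise. \emph{Triangulated categories of mixed motives}. Springer, 2019.

\bibitem[CD2]{CD2} D.-C.~Cisinski and F.~D\'eglise. \'Etale motives. \emph{Compos. Math.}, 152:556--666, 2016.

\bibitem[Chi]{Chi} C.~Chin. Independence of $\ell$ of monodromy groups. \emph{J. Amer. Math. Soc.}, 17:723--747, 2004.

\bibitem[Del]{Del} P.~Deligne. Cat\'egories tannakiennes. In \emph{The Grothendieck Festschrift II}, pages 111--195. Birkh\"auser, 1990.

\bibitem[DM]{DM} P.~Deligne and J.~S.~Milne. Tannakian categories. In \emph{Lecture Notes in Math.} 900, pages 101--228. Springer, 1982.

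\bibitem[Ja1]{Ja1} U.~Jannsen. Motives, numerical equivalence, and semi-simplicity. \emph{Invent. Math.}, 107:447--452, 1992.

\bibitem[Ja2]{Ja2} U.~Jannsen. On finite-dimensional motives and Murre's conjecture. In \emph{Algebraic cycles and motives}, vol.~2. Cambridge Univ. Press, 2007.

\bibitem[Kah]{Kah} B.~Kahn. \'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 36:977--1002, 2003.

\bibitem[LC]{LC} J.~Le and X.-W.~Chen. Karoubianness of a triangulated category. \emph{J. Algebra}, 310:452--457, 2007.

\bibitem[Lev]{Lev} M.~Levine. Tate motives and the vanishing conjectures for algebraic $K$-theory. In \emph{Algebraic $K$-theory and algebraic topology}, pages 167--188. Kluwer, 1993.

\bibitem[Mi1]{Mi1} J.~S.~Milne. Motives over finite fields. In \emph{Motives}, Proc. Sympos. Pure Math. 55.1, pages 401--459. Amer. Math. Soc., 1994.

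\bibitem[Mi2]{Mi2} J.~S.~Milne. Lefschetz motives and the Tate conjecture. \emph{Compos. Math.}, 117:45--76, 1999.

\bibitem[Mi3]{Mi3} J.~S.~Milne. On the Hodge, Tate, and standard conjectures for abelian varieties. arXiv:2612.32557.

\bibitem[MR]{MR} J.~S.~Milne and N.~Ramachandran. Motivic complexes over finite fields and the ring of correspondences at the generic point. \emph{Pure Appl. Math. Q.}, 5:1219--1252, 2009.

\bibitem[OAI]{OAI} OpenAI. The rational Hodge conjecture for CM abelian varieties. Preprint, github.com/openai/math, 2026.

\bibitem[Sug]{Sug} R.~Sugiyama. Motivic homology of a semiabelian variety over a perfect field. \emph{Doc. Math.}, 19:1061--1084, 2014.

\bibitem[Tat]{Tat} J.~Tate. Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T.~Honda). \emph{S\'eminaire Bourbaki}, exp.~352, 1968.

\end{thebibliography}
\end{document}
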